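\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\COP}{\mathcal{C}\mathrm{op}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Or}{\mathrm{Or}}
\newcommand{\Sub}{\mathrm{Sub}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Gr}{Gr}
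\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mor}{mor}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\setlist[enumerate]{label=\textup{(\roman*)}}
\title[The $K$-theory of Hecke algebras via lattices]
{The algebraic $K$-theory of Hecke algebras of reductive $p$-adic groups via lattices and d\'evissage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short algebraic proof of the theorem of Bartels and L\"uck that expresses the algebraic $K$-theory of the Hecke algebra of a closed subgroup of a reductive $p$-adic group in terms of its compact open subgroups. This includes a proof of the Farrell-Jones Conjecture for these algebras. The tools are the poset of lattice chains, localization along Grassmannians, and d\'evissage. The coefficient ring may be any regular ring containing $\IQ$.
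\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We prove the following result, whose terms are explained below.

\begin{theorem}[Main Theorem]\label{the:main}
Suppose that the td-group $G$ has a compact normal subgroup with quotient isomorphic to a closed subgroup of a reductive $p$-adic group. Let $R$ be a regular ring containing $\IQ$. Let $X$ be any model for $E_{\COP}(G)$, and let $\cali$ be the set of its isotropy groups.
\begin{enumerate}
\item\label{main:assembly} For all $n\in\IZ$ the projection $X\to G/G$ gives an isomorphism
\[
H_n^G(X;\bfK_R)\xrightarrow{\cong}H_n^G(G/G;\bfK_R)=K_n(\calh(G;R)).
\]
\item\label{main:ss} There is a strongly convergent first quadrant spectral sequence
\[
E^2_{p,q}=S\!H_p^{G,\cali}\bigl(X;\overline{K_q(\calh(?;R))}\bigr)\implies K_{p+q}(\calh(G;R)).
\]
\item\label{main:K0} Induction from the subgroups in $\cali$ gives an isomorphism
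\[
\colim_{U\in\Sub_\cali(G)}K_0(\calh(U;R))\xrightarrow{\cong}K_0(\calh(G;R)),
\]
which is identified with the map in~\ref{main:assembly} for $n=0$.
\item\label{main:negative} The group $K_n(\calh(G;R))$ vanishes for $n\le-1$.
\end{enumerate}
\end{theorem}

By a \emph{td-group} we mean a second countable, locally compact, totally disconnected Hausdorff group. A \emph{reductive $p$-adic group} is the group of $F$-points of a linear algebraic group with reductive identity component, where $F$ is a non-Archimedean local field of any characteristic. A unital ring is \emph{regular} if it is Noetherian and each finitely generated module has a finite projective resolution. We work with left modules.

The \emph{Hecke algebra} $\calh(G;R)$ is the convolution algebra of locally constant compactly supported functions $G\to R$. An action is \emph{smooth} if its isotropy groups are open. A model for $E_{\COP}(G)$ is a $G$-$CW$-complex with compact open isotropy groups on which each compact open subgroup has a weakly contractible fixed point set. The homology theory $H_*^G(-;\bfK_R)$ is recalled in Subsection~\ref{subsec:assembly}. The category $\Sub_\cali(G)$ and the groups $S\!H_*$ are recalled in Section~\ref{sec:proof}.

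For uniformly regular $R$, that is, under a uniform bound on the length of the resolutions, Theorem~\ref{the:main} is due to Bartels and L\"uck~\cite[Theorem~1.1]{BL-recipes}. It settles a question of Dat~\cite{Dat2003}, who had shown in~\cite{Dat2000} that for reductive $G$ and complex coefficients the map in~\ref{main:K0} is rationally surjective. The difficulty lies in assertion~\ref{main:assembly}, which~\cite{BL-recipes} imports from~\cite[Corollary~1.8]{BL-reductive}. The proof there uses controlled algebra, a transfer, and the geodesic flow on the Bruhat-Tits building to obtain an assembly theorem for covirtually cyclic subgroups. It then reduces to compact open subgroups and passes to closed subgroups, with the help of~\cite{BL-additive,BL-Hecke,BL-inheritance}. T\"onies~\cite{Toenies} has given a separate proof for reductive groups of rank one.

We prove all four assertions without using these results. The only substantial input consists of the general theorems on $K$-theory listed in Subsection~\ref{subsec:input}. No uniform bound on resolutions is needed, which confirms an expectation voiced in a footnote to~\cite[Corollary~1.8]{BL-reductive}. We do not treat the further results of~\cite{BL-reductive} on general Hecke categories.

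Here is the idea. Map $G$ properly to $\SL_N(F)$ and consider equivariant diagrams of modules indexed by the poset of lattices in $F^N$. The volume of a lattice is invariant and strictly monotone, so the $K$-theory of these diagrams is a sum of terms coming from stabilizers of lattices. Taking the colimit of a diagram is a localization onto the smooth representations of $G$. We filter its kernel by the dimension of the subspaces along which all elements of a diagram die. Because Grassmannians are compact, each filtration quotient is a category of torsion diagrams for a parabolic subgroup, and we can repeat the construction inside the subspace. At the end all stabilizers are increasing unions of compact groups, and d\'evissage applies.

The pattern of compactifying and then applying localization and d\'evissage goes back to Quillen's treatment of Laurent polynomial rings~\cite{Quillen} and Waldhausen's treatment of generalized free products~\cite{Waldhausen}. A compactification of the category of smooth representations, with boundary described by parabolic subgroups, was introduced by Bezrukavnikov and Kazhdan~\cite{BK}. Ours is a different category in the same spirit. Replacing a subgroup by the ambient group with induced coefficients is a standard device, used in another form in~\cite{BL-inheritance}. The deduction of \ref{main:ss}--\ref{main:negative} from~\ref{main:assembly} is the usual skeletal argument, as in~\cite{BL-recipes,DL}.

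\tableofcontents

\section{A brief review of localization and d\'evissage}\label{sec:review}

\subsection{Input from algebraic $K$-theory}\label{subsec:input}

We write $\bfK$ for the non-connective $K$-theory of small idempotent complete stable $\infty$-categories. It commutes with filtered colimits and is invariant under passing to opposite categories. On the perfect complexes over an additive category it agrees with the non-connective $K$-theory of that category. See~\cite{BGT,Schlichting} for these facts. We also use the following ones.

\begin{enumerate}[label=\textup{(K\arabic*)}]
\item\label{K:loc} \emph{Localization} \cite{Neeman,BGT}. Let $\cald$ be compactly generated, and let $\cald''$ be the localizing subcategory generated by a set $\cale$ of compact objects. Then the category $(\cald'')^c$ of compact objects of $\cald''$ equals $\cald''\cap\cald^c$ and is the thick subcategory generated by $\cale$. There is a cofiber sequence $\bfK((\cald'')^c)\to\bfK(\cald^c)\to\bfK((\cald/\cald'')^c)$.
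\item\label{K:add} \emph{Additivity} \cite{BGT}. Suppose that $\calc$ is generated as a thick subcategory by thick subcategories $\calc_a$ for $a\in\IZ$, and that all maps from $\calc_b$ to $\calc_a$ vanish for $b<a$. Then $\bigoplus_a\bfK(\calc_a)\simeq\bfK(\calc)$.
\item\label{K:dev} \emph{D\'evissage} \cite[Theorem~1.3]{Burklund-Levy}. Let $i\colon\calc\to\calc'$ be exact. Suppose that $\calc$ has a bounded $t$-structure, that $i$ is fully faithful on the heart, and that the image of $i$ generates $\calc'$ as a thick subcategory. Then $K_n(i)$ is bijective for $n\ge0$. This combines Quillen's d\'evissage~\cite{Quillen} with the theorem of the heart~\cite{Barwick}.
\item\label{K:BHS} \emph{The fundamental theorem} \cite{Saunier}. The group $K_{n-1}(\calc)$ is a natural retract of $K_n(\calc[t^{\pm1}])$. Here $\calc[t^{\pm1}]$ is the tensor product of $\calc$ with the perfect modules over the spherical group ring of $\IZ$.
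\item\label{K:reg} \emph{Regular rings} \cite[Chapter~XII]{Bass}. If $R$ is regular, then so is $R[t^{\pm1}]$, and $K_n(R)=0$ for $n<0$.
\end{enumerate}

If $R\supseteq\IQ$ is regular and $B$ is a finite-dimensional semisimple $\IQ$-algebra, then $R\otimes_\IQ B$ is regular. Indeed it is finite over $R$, and since $B$ is separable, each of its modules $M$ is a direct summand of $(R\otimes_\IQ B)\otimes_RM$.

\subsection{Perfect complexes with supports}

Let $\cala$ be a Grothendieck abelian category generated by finitely generated projective objects. The compact objects of its derived $\infty$-category $\cald(\cala)$ are the \emph{perfect} complexes, that is, those equivalent to bounded complexes of finitely generated projectives. We write $\langle-\rangle$ for the localizing subcategory of $\cald(\cala)$ generated by a class of objects.

Let $\cals\subseteq\cala$ be a Serre subcategory closed under direct sums. Denote by $\Perf(\cals)$ the category of perfect complexes in $\cald(\cala)$ with homology in $\cals$. A set $\cale$ of perfect objects of $\cals$ is a set of \emph{perfect generators} if every object of $\cals$ is a quotient of a direct sum of members of $\cale$.

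\begin{lemma}\label{lem:generators}
If $\cale$ is a set of perfect generators of $\cals$, then $\langle\cals\rangle=\langle\cale\rangle$. Moreover $\langle\cals\rangle^c=\Perf(\cals)$, and this is the thick subcategory generated by $\cale$.
\end{lemma}

\begin{proof}
An object of $\cals$ has a left resolution by direct sums of members of $\cale$. This resolution is the colimit of its bounded brutal truncations, so $\cals\subseteq\langle\cale\rangle$. Every object of $\langle\cals\rangle$ has homology in $\cals$, and every bounded complex with homology in $\cals$ lies in $\langle\cals\rangle$. Now apply~\ref{K:loc}.
\end{proof}

\begin{lemma}\label{lem:localization}
Let $\cals\subseteq\cala$ and $\cals'\subseteq\cala'$ be as above. Let $\rho\colon\cala\to\cala'$ be an exact functor with an exact right adjoint $\sigma$ that commutes with direct sums. Put $\cals''=\cals\cap\ker\rho$. Suppose that $\cals$, $\cals'$ and $\cals''$ have perfect generators, that $\rho(\cals)\subseteq\cals'$ and $\sigma(\cals')\subseteq\cals$, and that the counit $\rho\sigma\to\id$ is an isomorphism on $\cals'$. Then there is a cofiber sequence
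\[
\bfK(\Perf(\cals''))\to\bfK(\Perf(\cals))\xrightarrow{\rho}\bfK(\Perf(\cals')).
\]
\end{lemma}

\begin{proof}
The functors $\rho$ and $\sigma$ induce adjoint colimit preserving functors between $\langle\cals\rangle$ and $\langle\cals'\rangle$, and the counit is an equivalence. Thus $\langle\cals'\rangle$ is the quotient of $\langle\cals\rangle$ by the kernel of $\rho$. For $M\in\cals$ the unit $M\to\sigma\rho M$ is a map in $\cals$ that is inverted by $\rho$, so its kernel and cokernel lie in $\cals''$. Hence the fiber of the unit lies in $\langle\cals''\rangle$ for every object of $\langle\cals\rangle$. The kernel of $\rho$ on $\langle\cals\rangle$ is therefore $\langle\cals''\rangle$, and we conclude by Lemma~\ref{lem:generators} and~\ref{K:loc}.
\end{proof}

\section{The assembly map and equivariant diagrams}\label{sec:diagrams}

From now on $G$ and $R$ are as in Theorem~\ref{the:main}. Let $\calo$ be the valuation ring of $F$, with uniformizer $\varpi$ and valuation $v\colon F^\times\to\IZ$. A linear algebraic group has a closed embedding into a general linear group, and hence into a special linear group. So we can fix a proper continuous homomorphism
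\[
\varphi\colon G\to\Gamma:=\SL_N(F).
\]
Nothing else about $G$ will be used.

\subsection{A simplicial description of the assembly map}\label{subsec:assembly}

For a smooth $G$-set $Z$ consider the category of smooth $G$-representations $M$ over $R$ with a grading $M=\bigoplus_{z\in Z}M_z$ such that $gM_z=M_{gz}$. Let $\bfK_R(Z)$ be the $K$-theory of its perfect complexes. A $G$-map $Z\to Z'$ acts by coarsening the grading, and $\bfK_R$ takes disjoint unions to direct sums.

This is the functor used by Bartels and L\"uck. They take the $K$-theory of a category $\calb(G;R)[Z]$, see~\cite[Section~1]{BL-reductive} and~\cite[Section~2]{BL-inheritance}. Its objects are pairs $(z,U)$ with $U\subseteq G_z$ compact open. Its morphisms $(z,U)\to(z',U')$ are the elements of $e_{U'}\calh(G;R)e_U$ supported in $\{g\mid gz=z'\}$, where $e_U$ is the idempotent associated to $U$. This category is opposite to the full subcategory on the projective generators $\calh(G;R)e_U\cong R[G/U]$, graded by $gU\mapsto gz$.

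Restricting $\bfK_R$ to orbits yields the homology theory $H^G_*(-;\bfK_R)$ on smooth $G$-$CW$-complexes~\cite{DL}. On the realization of a simplicial smooth $G$-set $Z_\bullet$ it is given by the homotopy groups of $\hocolim_{\Delta^\op}\bfK_R(Z_\bullet)$.

Let $J$ be the $G$-set of $\calo$-lattices in $F^N$. Its isotropy groups are compact open, and every compact subgroup of $G$ fixes a lattice. For compact open $U$, the $U$-fixed set of $|J^{\bullet+1}|$ is the contractible space $|(J^U)^{\bullet+1}|$. Hence $|J^{\bullet+1}|$ is a model for $E_{\COP}(G)$.

\begin{definition}
A functor $\bfE$ from smooth $G$-sets to spectra \emph{satisfies descent} if $\hocolim_{\Delta^\op}\bfE(J^{\bullet+1})\to\bfE(\pt)$ is an equivalence.
\end{definition}

All models for $E_{\COP}(G)$ are $G$-homotopy equivalent, so Theorem~\ref{the:main}~\ref{main:assembly} says that $\bfK_R$ satisfies descent. Descent passes to retracts and homotopy colimits. If it holds for two terms of a cofiber sequence, then it holds for the third. For any $\bfE$ the functor $\bfE(J\times-)$ satisfies descent, because $J\times J^{\bullet+1}\to J$ has extra degeneracies.

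\subsection{Equivariant diagrams}

Let $A=C_c^\infty(\Gamma;R)$ be the ring of locally constant compactly supported functions with pointwise multiplication. The letter $e$ will denote the characteristic function of a compact open subset of $\Gamma$. An $A$-module is \emph{non-degenerate} if each of its elements is fixed by some $e$.

For a closed subgroup $P\subseteq\Gamma$ put $H=G\times P$. This group acts on $\Gamma$ by $(g,p)\gamma=\varphi(g)\gamma p^{-1}$, and the induced action on $A$ is smooth.

Call a poset $Q$ \emph{admissible} if its intervals are finite, each element has only finitely many immediate successors, and any two elements with a common lower bound have a least upper bound. Finite products of admissible posets are admissible. So is the poset $Q^\delta$ obtained from $Q$ by making distinct elements incomparable.

\begin{definition}
Let $Q$ be an admissible poset with a smooth order preserving $H$-action. An object of $\cala(P,Q)$ is a covariant functor $M$ from $Q$ to non-degenerate $A$-modules, together with a smooth $H$-action on $\bigoplus_qM(q)$. We require that the action commutes with the transition maps, that $hM(q)=M(hq)$, and that $h(ax)=(ha)(hx)$ for $a\in A$. Morphisms are the equivariant $A$-linear natural transformations.

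An element $x\in M(q)$ \emph{dies} at $q'\ge q$ if it maps to zero in $M(q')$, and \emph{survives} at $q'$ otherwise. We call $M$ \emph{torsion} if each $x\in M(q)$ survives at only finitely many $q'$. The full subcategory of torsion objects is denoted by $\calt(P,Q)$.
\end{definition}

Kernels, cokernels and direct sums in $\cala(P,Q)$ are formed pointwise. For $q\in Q$ and a finite set $\Sigma\subseteq Q_{\ge q}$ put
\[
I(q,\Sigma)=Q_{\ge q}\setminus\bigcup_{s\in\Sigma}Q_{\ge s}.
\]
Let $C\subseteq H$ be a compact open subgroup fixing $e$, $q$ and every element of $\Sigma$. Consider the $C$-equivariant diagram that is $Ae$ on $I(q,\Sigma)$, with identity transition maps, and zero elsewhere. Applying $\IZ H\otimes_{\IZ C}-$ gives an object $E(C,e,q,\Sigma)$ of $\cala(P,Q)$. A morphism from it to $M$ is the same as an element of $(eM(q))^C$ that dies at all $s\in\Sigma$.

Since $\IQ\subseteq R$, the functor $M\mapsto(eM(q))^C$ is exact. So the objects $E(C,e,q):=E(C,e,q,\emptyset)$ are finitely generated projective generators, and Section~\ref{sec:review} applies to $\cala(P,Q)$. They still generate if we allow only sufficiently small $C$.

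\begin{lemma}\label{lem:torsion}
\begin{enumerate}
\item\label{torsion:perfect} The objects $E(C,e,q,\Sigma)$ are perfect.
\item\label{torsion:generators} $\calt(P,Q)$ is a Serre subcategory closed under direct sums. The objects $E(C,e,q,\Sigma)$ for which $I(q,\Sigma)$ is finite and pointwise fixed by $C$ are perfect generators of it.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{torsion:perfect} For $\Sigma'\subseteq\Sigma$ let $s(\Sigma')$ be the least upper bound of $\Sigma'\cup\{q\}$. It is fixed by $C$. We use the Taylor resolution, whose $j$-th term is $\bigoplus_{|\Sigma'|=j}E(C,e,s(\Sigma'))$ and whose differentials are the alternating sums of the obvious maps. Before inducing from $C$ to $H$, its value at $q'\ge q$ is the tensor product of $Ae$ with the augmented chain complex of the simplex on $\{s\in\Sigma\mid s\le q'\}$. This is acyclic unless the vertex set is empty, so the complex resolves $E(C,e,q,\Sigma)$.

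\ref{torsion:generators} Suppose that $x\in M(q)$ survives exactly on the finite set $I$. A minimal element of $Q_{\ge q}\setminus I$ is $q$ or an immediate successor of an element of $I$. So these minimal elements form a finite set $\Sigma$, and $I=I(q,\Sigma)$. Thus $x$ is in the image of a morphism from one of the listed objects, and these are torsion.

Only closure under extensions remains to be checked. Let $M'\subseteq M$ and $M/M'$ be torsion, and let $x\in M(q)$. Choose $\Sigma$ as above for the class of $x$ in $M/M'$. The finitely many images of $x$ at the points of $\Sigma$ lie in $M'$, so $x$ survives only on a finite set.
\end{proof}

\subsection{The functors $\bfT(P,Q)$}

Let $Q$ be an admissible smooth $P$-poset and $Z$ a smooth $G$-set, with the trivial order. Then $H$ acts on $Z\times Q$, and we put
\[
\bfT(P,Q)(Z)=\bfK\bigl(\Perf(\calt(P,Z\times Q))\bigr).
\]
An object of $\cala(P,Z\times Q)$ is an object $M$ of $\cala(P,Q)$ with a decomposition $M=\bigoplus_zM_z$ of the underlying diagram such that $(g,p)M_z=M_{gz}$. Coarsening the decomposition is strictly functorial in $Z$ and exact, and it preserves the projective generators and the torsion objects. So $\bfT(P,Q)$ is a functor of $Z$. The functors that we use to compare such spectra can all be applied to $M$ and carry the decomposition along. The resulting maps are therefore natural in $Z$.

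\begin{lemma}\label{lem:stalk}
There is a natural equivalence $\bfT(\Gamma,\pt)\simeq\bfK_R$.
\end{lemma}

\begin{proof}
Every object $M$ of $\cala(\Gamma,\pt)$ is torsion. Its stalk $M_1=\colim_{e(1)=1}eM$ at $1\in\Gamma$ is a smooth $G$-representation, with $g$ acting as $(g,\varphi(g))$. Conversely, a smooth $G$-representation $M'$ gives the object $C_c^\infty(\Gamma;M')$ with the action $((g,p)f)(\gamma)=gf(\varphi(g)^{-1}\gamma p)$, and its stalk is $M'$.

Define a morphism $M\to C_c^\infty(\Gamma;M_1)$ by sending $x$ to the function whose value at $\gamma$ is the germ of $(1,\gamma)x$. It is injective, since an element of a non-degenerate module that vanishes near every point is zero. For any $y\in M_1$ and every sufficiently small compact open subgroup $\Gamma'\subseteq\Gamma$, its image contains the function with value $y$ on $\Gamma'$ and value $0$ elsewhere. Translating shows that it is surjective. So $M\mapsto M_1$ is an equivalence of categories, and it respects $Z$-gradings.
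\end{proof}

\section{The case of locally elliptic isotropy groups}\label{sec:elliptic}

We call a td-group \emph{locally elliptic} if it is the union of an increasing sequence of compact open subgroups. The goal of this section is the next theorem. It is the only step in the proof of Theorem~\ref{the:main}~\ref{main:assembly} that uses the regularity of $R$.

\begin{theorem}\label{the:elliptic}
Let $P\subseteq\Gamma$ be closed, and let $Q$ be an admissible smooth $P$-poset whose isotropy groups are locally elliptic. Then $\bfT(P,Q)$ satisfies descent.
\end{theorem}

It follows from Lemmas~\ref{lem:discrete} and~\ref{lem:devissage}. Throughout this section $P$ and $Q$ are as in the theorem.

\subsection{Trivially ordered sets}

\begin{lemma}\label{lem:discrete}
The functor $\bfT(P,Q^\delta)$ satisfies descent.
\end{lemma}

\begin{proof}
Evaluation at orbit representatives gives $\bfT(P,Q^\delta)\simeq\bigoplus_{q\in P\backslash Q}\bfT(P_q,\pt)$. Write $P_q$ as an increasing union of compact open subgroups $U_0\subseteq U_1\subseteq\cdots$. For $C\subseteq G\times U_0$, the generator $E(C,e,z)$ for $P_q$ is induced from the corresponding generators for the $U_a$, and it is their increasing union. Hence the groups of morphisms between generators are increasing unions as well, and $\bfT(P_q,\pt)\simeq\hocolim_a\bfT(U_a,\pt)$.

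It remains to treat $\bfT(U,\pt)$ for a compact subgroup $U\subseteq\Gamma$. Choose a lattice $j_0\in J$ fixed by $U$. The map $\tau\colon\Gamma\to J$, $\gamma\mapsto\gamma j_0$, is $G$-equivariant and $U$-invariant, and its fibers are compact open. Let $e_j$ be the characteristic function of $\tau^{-1}(j)$. Every non-degenerate $A$-module decomposes naturally as $M=\bigoplus_je_jM$. This defines an exact functor $\cala(U,Z)\to\cala(U,J\times Z)$ that is natural in $Z$ and is a section of the functor forgetting the $J$-grading. It sends $E(C,e,z)$ to $E(C,e,(j,z))$ if $0\ne e=ee_j$. These objects generate, so the functor preserves perfect complexes. Thus $\bfT(U,\pt)$ is a retract of $\bfT(U,\pt)(J\times-)$, which satisfies descent.
\end{proof}

\begin{lemma}\label{lem:regular}
Every finitely presented object of $\cala(P,Z\times Q^\delta)$ has a finite resolution by finitely generated projective objects.
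\end{lemma}

\begin{proof}
The category is a product over the orbits of $Z\times Q$, and a finitely presented object has only finitely many non-zero components. The factor belonging to $(z,q)$ is the category of non-degenerate modules over $R\otimes_\IQ B$. Here $B=C_c^\infty(\Gamma;\IQ)\rtimes H_0$ is the smooth crossed product by $H_0=G_z\times P_q$, that is, the convolution algebra $C_c^\infty(H_0\times\Gamma;\IQ)$.

We claim that every finite subset of $B$ lies in a finite-dimensional semisimple subalgebra. As supports are compact and $P_q$ is locally elliptic, we may replace $P_q$ by a compact open subgroup of $P_q$. This subgroup normalizes arbitrarily small compact open subgroups $\Gamma'\subseteq\Gamma$. So $B$ is the directed union of the algebras $C_c(\Gamma/\Gamma';\IQ)\rtimes H_0$. Since $\varphi$ is proper, $H_0$ acts on the discrete set $\Gamma/\Gamma'$ with compact open isotropy groups. The crossed product is a direct sum over the orbits, and an orbit $H_0/C$ contributes the algebra of finitely supported matrices over $\calh(C;\IQ)$ indexed by $H_0/C$. Finally, $\calh(C;\IQ)$ is the directed union of the rational group algebras of the finite continuous quotients of $C$. The claim follows.

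A finite presentation involves only finitely many elements of $B$. So a finitely presented module has the form $B1_{B_0}\otimes_{B_0}M_0$, where $B_0\subseteq B$ is finite-dimensional and semisimple with unit $1_{B_0}$, and $M_0$ is finitely generated over the regular ring $R\otimes_\IQ B_0$. The functor $B1_{B_0}\otimes_{B_0}-$ is exact because $B_0$ is semisimple, and it preserves finitely generated projectives. Apply it to a finite resolution of $M_0$.
\end{proof}

\subsection{Passing to torsion diagrams}

\begin{lemma}\label{lem:devissage}
There is a natural equivalence $\bfT(P,Q^\delta)\simeq\bfT(P,Q)$.
\end{lemma}

\begin{proof}
Let $i\colon\cala(P,Z\times Q^\delta)\to\cala(P,Z\times Q)$ equip an object with zero transition maps between distinct elements. This functor is exact and fully faithful. For $q\in Z\times Q$ and small $C$ it sends $E(C,e,q)$ to $E(C,e,q,\Sigma)$, where $\Sigma$ is the set of immediate successors of $q$. By Lemma~\ref{lem:torsion} it induces
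\[
i_R\colon\Perf(\cala(P,Z\times Q^\delta))\to\Perf(\calt(P,Z\times Q)).
\]
Each generator in Lemma~\ref{lem:torsion}~\ref{torsion:generators} has a finite filtration with quotients $iE(C,e,q')$ for $q'\in I(q,\Sigma)$. By Lemma~\ref{lem:generators} the image of $i_R$ generates the target.

By Lemma~\ref{lem:regular} and Schanuel's lemma, the finitely presented objects form an abelian subcategory of $\cala(P,Z\times Q^\delta)$. The same lemma shows that the perfect complexes are the bounded complexes with finitely presented homology. So the standard $t$-structure restricts to a bounded $t$-structure on the source of $i_R$, and $i_R$ is fully faithful on its heart. By~\ref{K:dev} the map $K_n(i_R)$ is bijective for $n\ge0$.

This holds for every regular ring $R\supseteq\IQ$. Replacing $R$ by $R[t^{\pm1}]$ tensors the generators of the source and of the target, and all Ext-groups between them, with $\IZ[t^{\pm1}]$. Hence $i_{R[t^{\pm1}]}$ is $i_R[t^{\pm1}]$. By~\ref{K:BHS} the map $K_{n-1}(i_R)$ is a retract of $K_n(i_{R[t^{\pm1}]})$. Descending induction on $n$, using~\ref{K:reg}, finishes the proof.
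\end{proof}

\section{Lattice chains and Grassmannians}\label{sec:lattices}

\subsection{Lattice chains}

Put $m=N!$. A \emph{lattice chain} in a finite-dimensional $F$-vector space $V$ is a sequence $\Lambda=(\Lambda_i)_{i\in\IZ}$ of $\calo$-lattices with $\Lambda_i\subseteq\Lambda_{i+1}$ and $\Lambda_{i+m}=\varpi^{-1}\Lambda_i$. These are the lattice sequences of period $m$ of~\cite{Bushnell-Kutzko}. Inclusions, sums and intersections are understood termwise.

The lattice chains form a poset $L(V)$, which is a point for $V=0$. It is admissible: intervals are finite because the residue field is finite, sums are least upper bounds, and $\Lambda<\Lambda'$ implies $\Lambda<\Lambda'\cap\varpi^{-1}\Lambda$.

Suppose $1\le d=\dim V\le N$. Let $\ell(\Lambda_i)\in\IZ$ be the length of $\Lambda_i$ relative to some fixed lattice, and put $\vol(\Lambda)=\sum_{i=0}^{m-1}\ell(\Lambda_i)$. This function is strictly increasing. For $p\in\GL(V)$ and the shift $\Lambda[a]_i=\Lambda_{i+a}$ we have
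\[
\vol(p\Lambda)=\vol(\Lambda)-m\,v(\det p),\qquad\vol(\Lambda[a])=\vol(\Lambda)+ad.
\]
Therefore the smooth action
\begin{equation}\label{eq:twist}
p*\Lambda=(p\Lambda)[\chi_V(p)],\qquad\chi_V(p)=\tfrac md\,v(\det p),
\end{equation}
preserves $\vol$. This twist is the reason for using chains rather than single lattices.

For a subspace $W\subseteq V$, we let the stabilizer of $W$ act on $L(V/W)$ by the same formula, with the same character $\chi_V$. We denote the resulting equivariant poset by $L(V,W)$. From now on $L(V)=L(V,0)$ carries the action~\eqref{eq:twist}. The map
\[
\pi\colon L(V)\to L(V,W),\qquad\Lambda\mapsto(\Lambda+W)/W,
\]
is surjective, preserves sums, and is equivariant for the stabilizer of $W$.

For a subspace $Y\subseteq V$ and $j\ge0$ put
\[
\Lambda(Y,j)=\Lambda+(Y\cap\varpi^{-j}\Lambda)\in L(V).
\]
This is monotone in $\Lambda$, $Y$ and $j$, and $p*(\Lambda(Y,j))=(p*\Lambda)(pY,j)$. We write $\Gr_k(V)$ for the compact space of $k$-dimensional subspaces of $V$.

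\begin{lemma}\label{lem:geometry}
Let $\Lambda\in L(V)$.
\begin{enumerate}
\item\label{geo:constant} For fixed $j$, the map $Y\mapsto\Lambda(Y,j)$ is locally constant on $\Gr_k(V)$.
\item\label{geo:cofinal} The chains $\Lambda(W,j)$ are cofinal in $\{\Lambda'\mid\pi\Lambda'\le\pi\Lambda\}$.
\item\label{geo:escape} If $Y\not\subseteq W$, then $j\mapsto\pi(\Lambda(Y,j))$ takes infinitely many values.
\item\label{geo:line} Suppose that $\overline\Lambda\in L(V,W)$ satisfies $\pi\Lambda\le\overline\Lambda$ and $\overline\Lambda\not\le\varpi^{-j-1}\pi\Lambda$. Then $\pi(\Lambda(Y,j))\le\overline\Lambda$ for some $Y$ of dimension $\dim W+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{geo:constant} The elements of $\GL(V)$ that fix every chain in the finite interval $[\Lambda,\varpi^{-j}\Lambda]$, for the untwisted action, form an open subgroup. Its orbits in $\Gr_k(V)$ are open, and the map is constant on them.

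\ref{geo:cofinal} Suppose $\Lambda'\subseteq\Lambda+W$, and choose $j\ge0$ with $\Lambda'\le\varpi^{-j}\Lambda$. If $x=y+w\in\Lambda'_i$ with $y\in\Lambda_i$ and $w\in W$, then $w\in\varpi^{-j}\Lambda_i$. So $\Lambda'\le\Lambda(W,j)$.

\ref{geo:escape} The union of the lattices $\pi(\Lambda(Y,j))_0$ contains the non-zero subspace $(Y+W)/W$.

\ref{geo:line} Choose $i$ and $y\in\overline\Lambda_i\setminus\varpi^{-j-1}(\pi\Lambda)_i$. The $\calo$-submodules of the line $Fy$ are totally ordered. So for $i\le i'<i+m$ we have
\[
Fy\cap\varpi^{-j}(\pi\Lambda)_{i'}\subseteq Fy\cap\varpi^{-j-1}(\pi\Lambda)_i\subseteq\calo y\subseteq\overline\Lambda_{i'}.
\]
By periodicity $Fy\cap\varpi^{-j}\pi\Lambda\subseteq\overline\Lambda$. Take for $Y$ the preimage of $Fy$ in $V$.
\end{proof}

\subsection{The filtration}

For the rest of this section let $P\subseteq\Gamma$ be closed, and let $V\subseteq F^N$ be a $P$-invariant subspace of dimension $d\ge1$. Assume that $P$ acts transitively on $\Gr_k(V)$ for each $0\le k\le d$. Choose $W_k\in\Gr_k(V)$, and let $P_k\subseteq P$ be its stabilizer.

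\begin{theorem}\label{the:filtration}
Let $Q$ be an admissible smooth $P$-poset. There are functors $\bfS_0,\dots,\bfS_{d+1}$ from smooth $G$-sets to spectra with
\[
\bfS_0\simeq0,\qquad\bfS_{d+1}\simeq\bfT(P,Q\times L(V)^\delta),
\]
and cofiber sequences
\[
\bfS_k\to\bfS_{k+1}\to\bfT(P_k,Q\times L(V,W_k))\qquad\text{for }0\le k\le d.
\]
For $k=d$ the third term is $\bfT(P,Q)$.
\end{theorem}

The proof occupies the remainder of the section. We fix a smooth $G$-set $Z$ and write $Q$ for $Z\times Q$. We abbreviate $L=L(V)$, and we write $h\Lambda$ for the action of $H=G\times P$ on $L$ through~\eqref{eq:twist}.

Let $M\in\cala(P,Q\times L)$. We say that $x\in M(q,\Lambda)$ \emph{dies along} a subspace $Y\subseteq V$ if it dies at $(q,\Lambda(Y,j))$ for some $j$. For $0\le k\le d+1$ let $\cals_k$ consist of those $M$ for which every $x\in M(q,\Lambda)$ satisfies the following two conditions.
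\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{cond:Q} There are only finitely many $q'$ such that $x$ survives at $(q',\Lambda)$.
\item\label{cond:L} The element $x$ dies along every $Y\in\Gr_k(V)$.
\end{enumerate}
Then $0=\cals_0\subseteq\cals_1\subseteq\dots\subseteq\cals_{d+1}$, and condition~\ref{cond:L} is empty for $k=d+1$. By Lemma~\ref{lem:geometry}~\ref{geo:constant} and the compactness of $\Gr_k(V)$, \emph{a single $j$ works for all $Y$ in~\ref{cond:L}}.

\begin{lemma}\label{lem:Sk}
Each $\cals_k$ is a Serre subcategory that is closed under direct sums and has perfect generators.
\end{lemma}

\begin{proof}
Condition~\ref{cond:Q} defines such a Serre subcategory by the proof of Lemma~\ref{lem:torsion}. Condition~\ref{cond:L} says that $\colim_jM(q,\Lambda(Y,j))=0$ for all $q$, $\Lambda$ and $Y$. These colimits are exact in $M$ and commute with direct sums.

Let $M\in\cals_k$ and $x\in M(q,\Lambda)$. Write the finite set in~\ref{cond:Q} as $I(q,\Sigma_Q)$ with $\Sigma_Q$ finite, and choose a single $j$ for~\ref{cond:L}. Then $x$ dies on the finite set
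\[
\Sigma=(\Sigma_Q\times\{\Lambda\})\cup\{(q,\Lambda(Y,j))\mid Y\in\Gr_k(V)\}.
\]
So $x$ is in the image of a morphism from $E(C,e,(q,\Lambda),\Sigma)$ for suitable $C$ and $e$. This object is perfect by Lemma~\ref{lem:torsion}. It satisfies~\ref{cond:Q} because $I(q,\Sigma_Q)$ is finite. It satisfies~\ref{cond:L} because $\Lambda'(Y,j)\ge\Lambda(Y,j)$ for $\Lambda'\ge\Lambda$.
\end{proof}

Put $\bfS_k(Z)=\bfK(\Perf(\cals_k))$. Conditions~\ref{cond:Q} and~\ref{cond:L} do not depend on the $Z$-grading, so this is a functor of $Z$.

\subsection{The top term}

\begin{lemma}\label{lem:top}
There is a natural equivalence $\bfT(P,Q\times L^\delta)\simeq\bfS_{d+1}$.
\end{lemma}

\begin{proof}
The restriction functor $\cala(P,Q\times L)\to\cala(P,Q\times L^\delta)$ is exact and has the exact left adjoint
\[
(\lambda M)(q,\Lambda)=\bigoplus_{\Lambda'\le\Lambda}M(q,\Lambda').
\]
The functor $\lambda$ preserves perfect complexes and sends torsion objects to $\cals_{d+1}$. Since $\vol$ is invariant, $\Perf(\calt(P,Q\times L^\delta))$ is the direct sum of the subcategories $\calc_a$, for $a\in\IZ$, of complexes supported on chains of volume $a$.

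Let $M\in\calc_a$. Since $\vol$ is strictly increasing, $\lambda M$ agrees with $M$ in volume $a$ and vanishes in smaller volumes. By adjunction, $\lambda$ is fully faithful on $\calc_a$, and there are no non-zero maps from $\lambda\calc_b$ to $\lambda\calc_a$ for $b<a$. The perfect generators of $\cals_{d+1}$ found in Lemma~\ref{lem:Sk} have $\Sigma=\Sigma_Q\times\{\Lambda\}$, so each of them lies in some $\lambda\calc_a$. Now apply Lemma~\ref{lem:generators} and~\ref{K:add}.
\end{proof}

\subsection{The filtration quotients}

Fix $0\le k\le d$. Put $W=W_k$ and $H'=G\times P_k$, and let $\cala'=\cala(P_k,Q\times L(V,W))$ and $\cals'=\calt(P_k,Q\times L(V,W))$. By transitivity $H'\backslash H\cong\Gr_k(V)$ is compact. Define
\[
\rho\colon\cala(P,Q\times L)\to\cala',\qquad(\rho M)(q,\overline\Lambda)=\colim_{\pi\Lambda\le\overline\Lambda}M(q,\Lambda).
\]
The index set is directed, so $\rho$ is exact. Lemma~\ref{lem:geometry}~\ref{geo:cofinal} gives
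\begin{equation}\label{eq:rho}
(\rho M)(q,\pi\Lambda)=\colim_jM(q,\Lambda(W,j)).
\end{equation}
Thus $\rho M=0$ if and only if all elements of $M$ die along $W$. By equivariance and transitivity they then die along every member of $\Gr_k(V)$. Hence $\cals_{k+1}\cap\ker\rho=\cals_k$.

The right adjoint $\sigma$ of $\rho$ is pullback along $\pi$ followed by smooth induction from $H'$ to $H$. Explicitly, $(\sigma M')(q,\Lambda)$ consists of the functions $f$ on $H$ that are right invariant under some open subgroup and satisfy
\[
f(h)\in M'(hq,\pi(h\Lambda)),\qquad f(h'h)=h'f(h)\quad\text{for }h'\in H'.
\]
The group $H$ acts by right translation, $A$ acts by $(af)(h)=(ha)f(h)$, and transition maps are applied to the values of $f$. A morphism $\rho M\to M'$ amounts to an $H'$-equivariant morphism $\alpha\colon M\to M'\circ(\id\times\pi)$, and its adjoint sends $x$ to the function $h\mapsto\alpha(hx)$. The counit is induced by $f\mapsto f(1)$.

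Choose a compact set $\Omega\subseteq H$ with $H=H'\Omega$. Each $f$ is determined by its restriction to $\Omega$, where it takes finitely many values. In particular $f$ is fixed by any $e$ of sufficiently large support, so the $A$-modules above are non-degenerate. For a compact open subgroup $C$ fixing $(q,\Lambda)$ we have the finite decomposition
\begin{equation}\label{eq:Mackey}
(\sigma M')(q,\Lambda)^C\cong\bigoplus_{h\in H'\backslash H/C}M'(hq,\pi(h\Lambda))^{H'\cap hCh^{-1}}.
\end{equation}
As $\IQ\subseteq R$, it follows that $\sigma$ is exact and commutes with direct sums.

\begin{lemma}\label{lem:quotients}
We have $\rho(\cals_{k+1})\subseteq\cals'$ and $\sigma(\cals')\subseteq\cals_{k+1}$. The counit $\rho\sigma M'\to M'$ is an isomorphism for $M'\in\cals'$.
\end{lemma}

\begin{proof}
Let $M\in\cals_{k+1}$. By~\eqref{eq:rho}, any element of $\rho M$ is the class $\overline x\in(\rho M)(q,\pi\Lambda)$ of some $x\in M(q,\Lambda)$. Choose $j$ such that $x$ dies at $(q,\Lambda(Y,j))$ for all $Y\in\Gr_{k+1}(V)$. Suppose that $\overline x$ survives at $(q',\overline\Lambda)$. Condition~\ref{cond:Q} leaves only finitely many possibilities for $q'$. By Lemma~\ref{lem:geometry}~\ref{geo:line}, the chain $\overline\Lambda$ lies in the finite interval $[\pi\Lambda,\varpi^{-j-1}\pi\Lambda]$. So $\rho M$ is torsion.

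Now let $M'\in\cals'$ and $f\in(\sigma M')(q,\Lambda)$. If $f$ survives at $(q',\Lambda)$, then for some $h\in\Omega$ the value $f(h)$ survives at $(hq',\pi(h\Lambda))$. There are finitely many such values, so $hq'$ lies in a finite set $Q_0$ depending only on $f$. The set $\Omega^{-1}Q_0$ is finite by smoothness. Hence $f$ satisfies~\ref{cond:Q}.

Next we prove the following claim for a subspace $Y\subseteq V$.
\begin{equation}\label{eq:dying}
\text{If $f(h)=0$ for all $h\in H$ with $hY\subseteq W$, then $f$ dies along $Y$.}
\end{equation}
Let $f_j$ be the image of $f$ at $(q,\Lambda(Y,j))$. The supports of the $f_j$ form a decreasing sequence of closed subsets of the compact space $H'\backslash H$. So it suffices to show, for each $h$, that $f_j(h)=0$ for large $j$. For $hY\subseteq W$ this holds by assumption. Otherwise the increasing sequence $\pi\bigl((h\Lambda)(hY,j)\bigr)$ takes infinitely many values, by Lemma~\ref{lem:geometry}~\ref{geo:escape}. Since $M'$ is torsion, $f(h)$ dies along this sequence. This proves~\eqref{eq:dying}.

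For $\dim Y=k+1$ the hypothesis of~\eqref{eq:dying} is empty. Hence $\sigma M'\in\cals_{k+1}$. For $Y=W$ the hypothesis says that $f$ vanishes on $H'$, that is, $f(1)=0$. Together with~\eqref{eq:rho} this shows that the counit is injective. It is surjective by~\eqref{eq:Mackey}, since every element of $M'(q,\pi\Lambda)$ is fixed by $H'\cap C$ for small $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:filtration}]
Lemma~\ref{lem:top} identifies $\bfS_{d+1}$. By Lemmas~\ref{lem:torsion}, \ref{lem:Sk} and~\ref{lem:quotients}, we can apply Lemma~\ref{lem:localization} with $\cals=\cals_{k+1}$ and $\cals''=\cals_k$. This gives the cofiber sequences. They are natural in $Z$ because $\rho$ commutes with coarsening the grading.
\end{proof}

\section{Proof of the Main Theorem~\ref{the:main}}\label{sec:proof}

\subsection{The assembly map}

Consider a flag $F^N=V_0\supsetneq V_1\supsetneq\dots\supsetneq V_r$ with $r\ge0$. Let $P(V_\bullet)\subseteq\Gamma$ be its stabilizer. This group acts smoothly on the admissible poset
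\[
Q(V_\bullet)=\prod_{j=1}^rL(V_{j-1},V_j).
\]

\begin{lemma}\label{lem:isotropy}
If $V_r=0$, then the isotropy groups of $Q(V_\bullet)$ are locally elliptic.
\end{lemma}

\begin{proof}
Let $U$ be the isotropy group of $(\Lambda^1,\dots,\Lambda^r)$, and let $p\in U$. We have $\chi_{V_0}(p)=0$, since $p\in\SL_N(F)$. Suppose that $\chi_{V_{j-1}}(p)=0$. Then $p$ fixes $\Lambda^j$ for the untwisted action, so its determinant on $V_{j-1}/V_j$ is a unit. Hence its determinant on $V_j$ is a unit too. By induction, $p$ fixes the lattice $\Lambda^j_0\subseteq V_{j-1}/V_j$ for every $j$.

Choose decompositions $V_{j-1}=Y_j\oplus V_j$ and regard $\Lambda_0^j$ as a lattice in $Y_j$. Then $p$ is block triangular, with blocks $p_{lj}\colon Y_j\to Y_l$ for $l\ge j$. It fixes the lattice $\bigoplus_j\varpi^{-aj}\Lambda^j_0$ if and only if $p_{lj}\Lambda_0^j\subseteq\varpi^{-a(l-j)}\Lambda_0^l$ for all $l>j$. So the stabilizers in $U$ of these lattices, for $a=0,1,2,\dots$, are compact open subgroups that increase and exhaust $U$.
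\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}~\ref{main:assembly}]
We show by induction on $d=\dim V_r$ that the functor $\bfT(P(V_\bullet),Q(V_\bullet))$ satisfies descent. For $d=0$ this follows from Lemma~\ref{lem:isotropy} and Theorem~\ref{the:elliptic}.

Let $d\ge1$, and put $V=V_r$, $P=P(V_\bullet)$ and $Q=Q(V_\bullet)$. The group $P$ contains a copy of $\SL(V)$, so it is transitive on each $\Gr_k(V)$, and Theorem~\ref{the:filtration} applies. For $k<d$ the pair $(P_k,Q\times L(V,W_k))$ is the one associated to the flag extended by $W_k$. So the third terms of the cofiber sequences satisfy descent for $k<d$, by the induction hypothesis. Starting from $\bfS_0\simeq0$, we conclude that $\bfS_1,\dots,\bfS_d$ satisfy descent.

The $P$-set $Q\times L(V)$ is the one associated to the flag extended by $0$. By Lemma~\ref{lem:isotropy} and Theorem~\ref{the:elliptic}, the functor $\bfS_{d+1}\simeq\bfT(P,Q\times L(V)^\delta)$ satisfies descent. Hence so does the cofiber $\bfT(P,Q)$ of $\bfS_d\to\bfS_{d+1}$. This completes the induction.

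For $r=0$ we find that $\bfT(\Gamma,\pt)$ satisfies descent. By Lemma~\ref{lem:stalk} this functor is $\bfK_R$.
\end{proof}

\subsection{The spectral sequence and the lower $K$-groups}

The category $\Sub_\cali(G)$ has $\cali$ as its set of objects. Its morphisms $U\to U'$ are the homomorphisms $c(g)\colon u\mapsto gug^{-1}$ with $g\in G$ and $gUg^{-1}\subseteq U'$, taken modulo inner automorphisms of $U'$. Let $\Or_\cali(G)$ be the category of the $G$-sets $G/U$ with $U\in\cali$. Sending the $G$-map $xU\mapsto xg^{-1}U'$ to $c(g)$ defines a functor $\Or_\cali(G)\to\Sub_\cali(G)$. It induces bijections
\begin{equation}\label{eq:Sub}
C_GU\backslash(G/U')^U\cong\mor_{\Sub_\cali(G)}(U,U'),
\end{equation}
where $C_GU$ is the centralizer of $U$ in $G$.

The cellular chain complexes of the spaces $X^U$ form a contravariant functor $C_*^{\Or}$ on $\Or_\cali(G)$. Those of the quotients $C_GU\backslash X^U$ form a contravariant functor $C_*^{\Sub}$ on $\Sub_\cali(G)$. For a covariant functor $\Phi$ from $\Sub_\cali(G)$ to abelian groups, $S\!H_*^{G,\cali}(X;\Phi)$ is by definition the homology of $C_*^{\Sub}\otimes_{\Sub_\cali(G)}\Phi$.

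\begin{proof}[Proof of Theorem~\ref{the:main}~\ref{main:ss}, \ref{main:K0} and~\ref{main:negative}]
Taking the summand at the base point identifies $G/U$-graded smooth representations of $G$ with smooth representations of $U$. Thus $\pi_q\bfK_R(G/U)=K_q(\calh(U;R))$. The $G$-map $xU\mapsto xg^{-1}U'$ corresponds to induction along $c(g)$. Up to natural isomorphism this depends only on the class of $c(g)$ in $\Sub_\cali(G)$. So these groups define a functor $\Phi_q=\overline{K_q(\calh(?;R))}$ on $\Sub_\cali(G)$.

For compact $U$, the algebra $\calh(U;R)$ is the directed union of the regular rings $R[U/U']$, where $U'$ runs through the open normal subgroups. By~\ref{K:reg} we have $\Phi_q=0$ for $q<0$.

The skeletal filtration of $X$ gives a spectral sequence for $H_*^G(X;\bfK_R)$, whose $q$-th row on the first page is $C_*^{\Or}\otimes_{\Or_\cali(G)}\Phi_q$, see~\cite[Theorem~4.7]{DL}. It lies in the first quadrant and the filtration is exhaustive, so it converges strongly. The projections $X^U\to C_GU\backslash X^U$ induce a chain map
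\[
C_*^{\Or}\otimes_{\Or_\cali(G)}\Phi_q\to C_*^{\Sub}\otimes_{\Sub_\cali(G)}\Phi_q.
\]
This map is an isomorphism. Indeed, by~\eqref{eq:Sub} and the Yoneda lemma, both sides are in degree $p$ the sum of the groups $\Phi_q(U)$ over the equivariant cells $G/U\times D^p$ of $X$. Together with~\ref{main:assembly} this proves~\ref{main:ss}, and~\ref{main:negative} follows.

For $U\in\cali$ the space $C_GU\backslash X^U$ is non-empty and path connected. So $H_0(C_*^{\Sub})$ is the constant functor $\IZ$. Right exactness of the tensor product gives
\[
H_0^G(X;\bfK_R)\cong E^2_{0,0}\cong\IZ\otimes_{\Sub_\cali(G)}\Phi_0=\colim_{U\in\Sub_\cali(G)}K_0(\calh(U;R)).
\]
On the term for $U$ this identification is induced by any $G$-map $G/U\to X$. Its composite with the assembly map is therefore induced by $G/U\to G/G$, which is induction from $U$ to $G$. This proves~\ref{main:K0}.
\end{proof}

\end{document}
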